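\documentclass[11pt,oneside]{amsart}
\calclayout

\usepackage{amsmath,amssymb,amsfonts,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\title[Quasicocycles and the simplicial volume of special manifolds]{An extension theorem for quasicocycles and the simplicial volume of special manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\U}{\mathcal U}
\newcommand{\wall}{\mathcal W}
\newcommand{\Bam}{B_{\mathrm{am}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\begin{abstract}
We determine the bounded classes of every virtually compact special group in every degree: a real cohomology class is bounded if and only if it is pulled back from the classifying space for amenable subgroups. This is a converse to Gromov's vanishing theorem. The main tool is an extension theorem for quasicocycles on the parabolic subgroups of a right-angled Coxeter group.

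As an application, we prove Gromov's conjecture on simplicial volume and $L^2$-Betti numbers for closed aspherical manifolds with virtually compact special fundamental group. If the simplicial volume of such a manifold vanishes, then so do its $L^2$-Betti numbers and its Euler characteristic. We also give a finite combinatorial criterion for a right-angled Davis manifold to have positive simplicial volume, which solves a problem studied by Milizia.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group. A class in $H^n(G;\R)$ is \emph{bounded} if it is represented by a cocycle that is bounded as a function. Dually, the \emph{$\ell^1$-seminorm} $\|z\|_1$ of a class $z\in H_n(G;\R)$ is the infimum of the $\ell^1$-norms of its representing cycles. If $G$ is the fundamental group of a closed oriented aspherical manifold $M$, then the seminorm of the fundamental class is the \emph{simplicial volume} $\|M\|$ (see \cite{Gro82,Fri17}). In degree two, boundedness is an extension problem: the Euler class of a central extension by $\Z$ is bounded exactly when the identity of $\Z$ extends to a quasimorphism (see \cite{FMS25}). The basic problem in all degrees is the following.

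\begin{que}\label{Problem}
Which cohomology classes of a given group are bounded? In particular, which closed aspherical manifolds have positive simplicial volume?
\end{que}

For hyperbolic groups, the answer is due to Neumann and Reeves in degree two and to Mineyev in general.

\begin{thm}\cite{NR97,Min01}\label{Mineyev}
If $G$ is hyperbolic and $n\ge2$, then every class in $H^n(G;\R)$ is bounded.
\end{thm}

Tao \cite{Tao25} developed the argument of Neumann and Reeves into an extension theorem for quasimorphisms, which applies when a relative Cayley graph is hyperbolic. It recovers the theorem of Hull and Osin \cite{HO13} for quasimorphisms, and it shows that certain Euler classes of quotients of mapping class groups are bounded. Tao asks whether there is a version for quasicocycles of higher degree.

Beyond hyperbolic groups, amenable subgroups obstruct boundedness. Let $Z_G$ be the set of all left cosets of amenable subgroups of $G$, and let $EZ_G$ be the simplicial set whose $k$-simplices are the $(k+1)$-tuples in $Z_G$. This is a classifying space for the family of amenable subgroups. Put $\Bam G:=EZ_G/G$. Every bounded class lies in the image of the natural map $H^*(\Bam G;\R)\to H^*(G;\R)$. This fact underlies Gromov's vanishing theorem for amenable covers \cite{Gro82,LS20}.

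A group is \emph{virtually compact special} if it has a finite-index subgroup that is the fundamental group of a compact special cube complex \cite{HW08}. Our main theorem says that for these groups there is no other obstruction.

\begin{thm}\label{MainThm}
Let $G$ be a virtually compact special group and $n\ge0$.
\begin{enumerate}
\item A class in $H^n(G;\R)$ is bounded if and only if it lies in the image of $H^n(\Bam G;\R)$.
\item A class $z\in H_n(G;\R)$ satisfies $\|z\|_1=0$ if and only if it maps to zero in $H_n(\Bam G;\R)$.
\end{enumerate}
\end{thm}

Gromov conjectured that a closed aspherical manifold with zero simplicial volume has vanishing $L^2$-Betti numbers, and hence zero Euler characteristic (see \cite[p.~232]{Gro93} and \cite[Conjecture 14.1]{Luc02}). Sauer \cite{Sau09} obtained this conclusion from the stronger hypothesis that there is an amenable cover of small multiplicity. Kim and Wan \cite{KW25} treated the Euler characteristic of nonpositively curved Riemannian $4$-manifolds. We refer to \cite{LMR22} for a survey. Theorem \ref{MainThm} turns the vanishing of the simplicial volume into a homological condition, and this proves the conjecture for special manifolds of any dimension.

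\begin{thm}\label{GromovConj}
Let $M$ be a closed oriented aspherical manifold whose fundamental group is virtually compact special. If $\|M\|=0$, then all $L^2$-Betti numbers of $\widetilde M$ vanish. In particular, $\chi(M)=0$.
\end{thm}

The main examples come from reflection groups \cite{Dav08}. For a finite simplicial complex $L$ with vertex set $S$, let $M_L$ be the union of the faces of the cube $[-1,1]^S$ whose set of free coordinates is a simplex of $L$ or is empty. If $L$ is a flag triangulation of the sphere $S^{n-1}$, then $M_L$ is a closed orientable aspherical $n$-manifold, called the \emph{Davis manifold} of $L$. Milizia \cite{Mil24} posed the problem of characterizing the $L$ with $\|M_L\|>0$, solved it for $n=3$, and investigated Gromov's question on the Euler characteristic for $n=4$. Theorem \ref{GromovConj} answers the latter question for all $n$, and the next theorem gives the characterization.

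Let $\widehat L\supset L$ be the simplicial complex whose simplices are the sets $A\subset S$ in which each vertex is adjacent in $L$ to all but at most one of the others.

\begin{thm}\label{DavisThm}
Let $L$ be a flag triangulation of $S^{n-1}$, where $n\ge2$. Then $\|M_L\|>0$ if and only if the fundamental class of $L$ is nonzero in $H_{n-1}(\widehat L;\Q)$.
\end{thm}

For example, if $L$ is a square, then $\widehat L$ is a $3$-simplex and $M_L$ is a torus. If $L$ is a pentagon, then $\widehat L$ is a M\"obius band with core $L$, and $M_L$ is a hyperbolic surface.

The geometric step in our proofs is a chain retraction (Proposition \ref{Retraction}). Its dual form is the following extension theorem, in which the degree and the coefficients are arbitrary.

\begin{thm}\label{ExtThm}
Let $W$ be an infinite irreducible right-angled Coxeter group with finite standard generating set $S$. Let $V$ be a normed space with a linear isometric $W$-action, and let $k\ge1$. For each $A\subsetneq S$, let $\varphi_A$ be a $V$-valued $k$-quasicocycle on $W_A=\langle A\rangle$. Assume that $\varphi_A$ restricts to $\varphi_B$ whenever $B\subset A$. Then there is a $k$-quasicocycle $\Phi$ on $W$ extending every $\varphi_A$. Its defect satisfies $D(\Phi)\le C\max_A D(\varphi_A)$, where $C$ depends only on $(W,S)$ and $k$.
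\end{thm}

Frigerio, Pozzetti, and Sisto \cite{FPS15} extended quasicocycles of higher degree from hyperbolically embedded subgroups. Their theorem does not apply here, because the subgroups $W_A$ and their conjugates usually have infinite intersections.

To deduce Theorem \ref{MainThm}, we straighten simplices in each $W_A$, by induction on $A$. When $W_A$ is a direct product, we take the product of the straightenings of its factors. When it is irreducible, we extend from its proper parabolic subgroups. The extension is unbounded only in degree one, and we use amenable subgroups to correct it there. Our argument depends on specialness, so we leave the following open.

\begin{que}
Does Theorem \ref{GromovConj} hold whenever $\pi_1(M)$ is cocompactly cubulated, or hierarchically hyperbolic?
\end{que}

\subsection*{Structure of the paper}
Section \ref{Pre} collects facts about bounded classes and right-angled Coxeter groups. In Section \ref{Sec_Ext} we construct the retraction and prove Theorem \ref{ExtThm}. Section \ref{Sec_Main} carries out the induction and proves Theorem \ref{MainThm}. Theorems \ref{GromovConj} and \ref{DavisThm} are proved in Section \ref{Sec_App}.

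\section{Preliminaries}\label{Pre}

\subsection{Bounded classes and quasicocycles}
Coefficients are real unless stated otherwise. For a simplicial set $E$, let $\R[E]$ be the simplicial vector space that it spans. Let $C_*(E)$ be its normalized chain complex, with the $\ell^1$-norm given by the basis of nondegenerate simplices. For a nonempty set $Z$, let $EZ$ be the contractible simplicial set whose set of $k$-simplices is $Z^{k+1}$.

Let $V$ be a normed space with a linear isometric action of a group $G$. A \emph{$k$-quasicocycle} is an equivariant linear map $\varphi:C_k(EG)\to V$ whose \emph{defect}
\[D(\varphi):=\sup\{\|\varphi(\partial\sigma)\|\mid\sigma\in G^{k+2}\}\]
is finite. For $k=1$ and trivial coefficients, these are the quasimorphisms that vanish at the identity.

Suppose that $G$ acts on a contractible simplicial set $E$. There is an equivariant augmentation-preserving chain map $C_*(EG)\to C_*(E)$, and it is unique up to equivariant homotopy. It induces natural maps
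\[H_*(G)\to H_*(E/G),\qquad H^*(E/G)\to H^*(G).\]
We say that a class \emph{comes from} $E$ if it is in the image of the second map.

\begin{lem}\label{Amenable}
Assume that the vertex stabilizers of $E$ are amenable.
\begin{enumerate}
\item Every bounded class of $G$ comes from $E$.
\item Every class that comes from $EZ_G$ comes from $E$.
\item If all classes that come from $E$ are bounded, then $\|z\|_1=0$ exactly when $z\in H_*(G)$ maps to zero in $H_*(E/G)$.
\end{enumerate}
\end{lem}

\begin{proof}
The vertex set of $E$ maps equivariantly to $Z_G$. This gives an equivariant map $E\to EZ_G$ and proves (2). Since $Z_G$ has amenable stabilizers, bounded cohomology is computed by the bounded invariant alternating cochains on $EZ_G$ (see \cite[Chapter 4]{Fri17}). So bounded classes come from $EZ_G$, and (1) follows from (2). By the Hahn--Banach theorem, $\|z\|_1=0$ if and only if every bounded class vanishes on $z$ (see \cite[Chapter 6]{Fri17}). Together with (1), this gives (3).
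\end{proof}

\subsection{Right-angled Coxeter groups}
Let $L$ be a finite flag complex with vertex set $S$. We count the empty set as a simplex. The associated \emph{right-angled Coxeter group} is
\[W=\langle S\mid s^2\ (s\in S),\ [s,t]\ (\{s,t\}\in L)\rangle.\]
The \emph{parabolic subgroup} $W_A$ generated by $A\subset S$ is the right-angled Coxeter group of the full subcomplex on $A$, and $W_A\cap W_B=W_{A\cap B}$. We write $A\perp B$ if $A$ and $B$ are disjoint and commute elementwise. In that case $W_{A\cup B}=W_A\times W_B$. A nonempty set $A$, or the group $W_A$, is \emph{irreducible} if the graph joining the non-commuting pairs in $A$ is connected. Every $A$ is uniquely a union of irreducible \emph{components} $A_i$ with $A_i\perp A_j$ for $i\ne j$.

The Davis complex $X$ is a CAT(0) cube complex with vertex set $W$, in which the edge $\{g,gs\}$ has label $s$. Each coset $gW_A$ spans a convex subcomplex $gX_A$, and the cubes are the $gX_A$ with $A\in L$. A connected subcomplex whose edge labels belong to $A$ lies in some $gX_A$. We call the hyperplanes of $X$ \emph{walls}. All edges dual to a wall have the same label. We use the following standard facts (see \cite{Dav08,HW08}).
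\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} Walls that cross have distinct commuting labels.
\item\label{W2} Let $\wall(x,y)$ be the set of walls separating the vertices $x$ and $y$. Order it by declaring $u<u'$ when $u$ separates $x$ from $u'$. Two of these walls are incomparable exactly when they cross. An edge geodesic from $x$ to $y$ crosses each of them once, in an order extending $<$. The map $v\mapsto\wall(x,v)$ is a bijection from the vertices of such geodesics to the downward closed subsets of $\wall(x,y)$.
\item\label{W3} Any three vertices have a \emph{median}, which lies on an edge geodesic between each two of them.
\item\label{W4} The convex hull of a finite set $F\subset W$ is a finite convex subcomplex. A wall meets it exactly when it separates two points of $F$.
\end{enumerate}

By Haglund and Wise \cite{HW08}, the fundamental group of a compact special cube complex is a retract of a finite-index subgroup of a finitely generated right-angled Artin group. By Davis and Januszkiewicz \cite{DJ00}, the latter has finite index in a right-angled Coxeter group. So we have the following.

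\begin{thm}\cite{HW08,DJ00}\label{HW}
Every virtually compact special group has a finite-index subgroup that is a retract of a finite-index subgroup of a finitely generated right-angled Coxeter group.
\end{thm}

\section{Extending quasicocycles}\label{Sec_Ext}

In this section $S$ is irreducible and $|S|\ge2$. We can therefore fix a sequence $a_0,a_1,\dots,a_m$ in $S$, with $m\ge1$, such that every element of $S$ occurs and $a_i$ does not commute with $a_{i+1}$ for any $i$.

\begin{defn}
A simplex of $EW$ is \emph{peripheral} if its vertices lie in a coset $gW_A$ with $A\ne S$. Equivalently, some label does not occur among the walls separating its vertices. Let $P\subset EW$ be the simplicial subset of peripheral simplices.
\end{defn}

The \emph{size} of a chain is the maximum of its norm and the number of simplices in its support. Our goal is the following statement.

\begin{prop}\label{Retraction}
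There is a $W$-equivariant chain map $r:C_*(EW)\to C_*(P)$ that is the identity on $C_*(P)$, such that for each $k\ne1$ the images of the $k$-simplices have uniformly bounded size.
\end{prop}

\subsection{Peripheral paths}
We first choose paths in $P$ that cancel along the legs of every triangle. Rips and Sela \cite{RS95} used exact cancellation of this kind in hyperbolic groups. Our last step, antisymmetrizing and passing through the center of a triangle, is the one used in \cite{Min01} and \cite{Tao25}.

\begin{lem}\label{Paths}
There is an equivariant linear map $q:C_1(EW)\to C_1(P)$ with $\partial q=\partial$, such that $q(e)$ and $q(\partial\sigma)$ have uniformly bounded size for all peripheral edges $e$ and all $2$-simplices $\sigma$ of $EW$.
\end{lem}

\begin{proof}
A \emph{thread} of $(x,y)$ is a sequence $u_0<\dots<u_m$ in $\wall(x,y)$ such that $u_i$ has label $a_i$, and $u_{i+1}$ is the least wall with label $a_{i+1}$ above $u_i$. By \ref{W1}, walls with the same label are linearly ordered, so any term of a thread determines the later terms. If $x,v,v',y$ occur in this order on a geodesic, then the threads of $(v,v')$ are the threads of $(x,y)$ that are contained in $\wall(v,v')$.

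Suppose first that $(x,y)$ has no thread. Then $a_0\cdots a_m$ is not a subsequence of the label of a geodesic from $x$ to $y$. Indeed, such a subsequence gives an increasing sequence of walls by \ref{W1} and \ref{W2}, and lowering its terms one after another produces a thread. So the label can be written as
\[w_0\,(a_0w_1)\cdots(a_{j-1}w_j),\]
where $j\le m$ and the letter $a_i$ does not occur in the word $w_i$. Each of these $j+1$ factors omits a letter. Hence $x$ and $y$ are joined by a path $c(x,y)$ of at most $m+1$ peripheral edges. Since $W$ acts freely, we can choose these paths equivariantly, with $c(x,x)=0$.

For general $(x,y)$, call a wall \emph{marked} if it is the last term of a thread. Let $u^1<\dots<u^l$ be the marked walls. Using \ref{W2}, define vertices $p_1,\dots,p_l$ by
\[\wall(x,p_i)=\{u\in\wall(x,y)\mid u<u^i\},\]
and put $p_0=x$ and $p_{l+1}=y$. These vertices occur in order on a geodesic. The set $\wall(p_0,p_1)$ contains no marked wall. For $i\ge1$, the only marked wall in $\wall(p_i,p_{i+1})$ is $u^i$, which is minimal in that set. So no pair $(p_i,p_{i+1})$ has a thread, and we may define
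\[Q(x,y):=\sum_{i=0}^l c(p_i,p_{i+1}).\]

We claim that if $v$ lies on a geodesic from $x$ to $y$, then
\begin{align}\label{Additive}
Q(x,y)-Q(x,v)-Q(v,y)\quad\text{has uniformly bounded size.}
\end{align}
The threads of $(x,y)$ are of three kinds.
\begin{enumerate}[label=(\roman*)]
\item Threads of $(x,v)$. These give the same vertex for $(x,y)$ as for $(x,v)$, because $\wall(x,v)$ is downward closed.
\item Threads of $(v,y)$. Each wall in $\wall(x,v)$ shares its label with a term of such a thread, and so lies below that term. Thus all of $\wall(x,v)$ lies below the last term. Hence the thread gives the same vertex for $(x,y)$ as for $(v,y)$.
\item Threads with $u_i\in\wall(x,v)$ and $u_{i+1}\in\wall(v,y)$ for some $i$. Every wall of $\wall(v,y)$ with label $a_{i+1}$ lies above $u_i$, so $u_{i+1}$ is the least such wall. The last term is therefore determined by $i$, and these threads give at most $m$ marked walls.
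\end{enumerate}
So the vertex sequence of $(x,y)$ is obtained by concatenating those of $(x,v)$ and $(v,y)$, deleting the junction $v$, and inserting at most $m$ vertices. The chain in (\ref{Additive}) is thus a signed sum of at most $3(m+1)$ of the paths $c(\cdot,\cdot)$. This proves the claim.

Now put $q(x,y):=\frac12(Q(x,y)-Q(y,x))$. Then $q$ is antisymmetric and also satisfies (\ref{Additive}). If we split the three sides of a triangle $\sigma$ at its median, then the six resulting terms cancel in pairs. So $q(\partial\sigma)$ has uniformly bounded size. Finally, a peripheral edge has no thread in either direction, so its image has uniformly bounded size.
\end{proof}

\subsection{Filling peripheral cycles}
A peripheral edge can be arbitrarily long in $X$. Nevertheless, cycles of bounded size in $P$ have fillings of bounded size. Call a subset of $X$ \emph{small} if it lies in some $gX_A$ with $A\ne S$.

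\begin{lem}\label{Cover}
For every $t$ there is $t'$ such that the following holds. Let $F\subset W$ have at most $t$ elements, and assume that the graph of peripheral edges on $F$ is connected. Then the convex hull $H$ of $F$ is a union of at most $t'$ small subcomplexes.
\end{lem}

\begin{proof}
Call a wall with label $a_0$ an \emph{$a_0$-wall}. These walls are pairwise disjoint. Their carriers are small, since they contain no edge with label $a_1$. Sort the $a_0$-walls that meet $H$ into classes according to the partition of $F$ that they induce. There are fewer than $2^t$ classes.

Fix a class, with partition $F=F_-\sqcup F_+$. Its walls are nested, and we list them as $w_1,\dots,w_N$ from $F_-$ to $F_+$. Let $h:H\to[0,N]$ be the map, affine on cubes, that sends a vertex to the number of $w_i$ separating it from $F_-$. Then $h(F_-)=0$ and $h(F_+)=N$. For $0<c<N$, the sets $\{h<c\}$ and $\{h>c\}$ are connected. For integers $i\le j$, the set $h^{-1}[i,j]$ is a convex subcomplex.

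If a wall $u$ meets $H$, then $J(u):=h(u\cap H)$ is a closed interval. By \ref{W4}, the wall $u$ separates two points of $F$. Consequently:
\begin{itemize}
\item[$(*)$] If $J(u)\subset(0,N)$, then $u$ separates $\{h<\min J(u)\}$ from $\{h>\max J(u)\}$. In particular, it separates $F_-$ from $F_+$.
\end{itemize}
For an $a_0$-wall $u$, the interval $J(u)$ is a point. By $(*)$, this point is $0$ or $N$ unless $u$ is one of the $w_i$. Hence $h^{-1}(i)$ has no edge with label $a_0$, and is small, for every integer $0<i<N$.

We will cover the \emph{slab} $h^{-1}(0,N)$ by a bounded number of small subcomplexes. This suffices. Indeed, the complement of the slabs of all classes is a union of boundedly many convex subcomplexes, one for each way of choosing $\{h=0\}$ or $\{h=N\}$ for every class. None of them has an edge with label $a_0$, so they are small.

Call an interval $I\subset[1,N-1]$ with integer endpoints \emph{full} if every label occurs on an edge of $h^{-1}(I)$. Let $I_1<\dots<I_b$ be disjoint full intervals. We claim that if $u$ has label $a_k$, then $J(u)$ meets at most $2^k$ of them. This holds for $k=0$. Assume it for $k$, and suppose that $u'$ has label $a_{k+1}$ and that $J(u')$ meets $2^{k+1}+1$ consecutive intervals. Choose $u$ with label $a_k$ such that $J(u)$ meets the middle one. By induction, $J(u)$ lies strictly between the two outer ones. By $(*)$, the wall $u'$ has points on both sides of $u$. So $u$ and $u'$ cross, which contradicts \ref{W1}. This proves the claim.

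It follows that $b\le2^{m+1}$. Otherwise, for each label we could choose a wall $u$ such that $J(u)$ meets $I_{2^m+1}$. By the claim $J(u)\subset(0,N)$, so $u$ separates $F_-$ from $F_+$. Then no peripheral edge could join $F_-$ to $F_+$, contrary to our assumption.

Finally, partition the integers in $[1,N-1]$ from left to right into intervals, ending each interval as soon as it becomes full. There are at most $2^{m+1}+1$ intervals. For each such interval $[i,j]$, both $h^{-1}[i,j-1]$ and $h^{-1}(j)$ are small, the first being possibly empty. These subcomplexes, together with the carriers in $H$ of the walls $w_i$ and $w_j$ for each interval and of $w_N$, cover the slab.
\end{proof}

\begin{lem}\label{Fill}
For every $k\ge1$ and every $t$ there is $t'$ such that each cycle in $C_k(P)$ of size at most $t$ is the boundary of a chain in $C_{k+1}(P)$ of size at most $t'$.
\end{lem}

\begin{proof}
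Let $z$ be such a cycle, and let $F$ be the vertex set of its support. Since $k\ge1$, we can treat the components of the support separately, so we assume that the support is connected. Let $H$ be the convex hull of $F$. By Lemma \ref{Cover}, $H$ is covered by a bounded number of subcomplexes $H_i=H\cap g_iX_{A_i}$ with $A_i\ne S$. After adding at most $t$ more of them, the vertices of each simplex of $z$ lie in a single $H_i$.

Let $K\subset P$ be the union of the simplicial sets $E(H_i\cap W)$. This cover of $K$ has the same nerve as the cover of $H$ by the $H_i$. In both covers all nonempty intersections are contractible. By the nerve theorem, $K$ is homotopy equivalent to $H$, so $z$ bounds in $K$.

Say that two vertices of $H$ have the same type if they belong to the same sets $H_i$. Choose one vertex of each type. Fix the vertices in $F$, and send every other vertex to the chosen vertex of its type. This defines a simplicial map $K\to K$ that fixes $z$. So $z$ bounds in a simplicial subset of $P$ with a bounded number of vertices. There are only finitely many such simplicial subsets up to isomorphism, and each has finite-dimensional chain groups. Hence $z$ has a filling of bounded size.
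\end{proof}

\begin{proof}[Proof of Proposition \ref{Retraction}]
Let $r$ be the identity on $C_*(P)$, which contains all vertices. On non-peripheral edges put $r=q$. By Lemma \ref{Paths}, $r(\partial\sigma)$ has uniformly bounded size for all $2$-simplices $\sigma$.

Let $k\ge2$, and suppose that $r$ has been defined in lower degrees. For a non-peripheral nondegenerate $k$-simplex $\sigma$, the chain $r(\partial\sigma)$ is a $(k-1)$-cycle in $P$ of uniformly bounded size. Define $r(\sigma)$ to be a filling given by Lemma \ref{Fill}. We make this choice for one simplex in each orbit, and extend it using the free action of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ExtThm}]
Each simplex lies in a unique smallest coset of a parabolic subgroup. So the compatible maps $\varphi_A$ define an equivariant map $\varphi:C_k(P)\to V$, and $\|\varphi\partial\|\le\max_A D(\varphi_A)$. Put $\Phi:=\varphi r$. Then $\Phi$ extends $\varphi$, and $\Phi\partial=\varphi\partial r$. Since $k+1\ge2$, Proposition \ref{Retraction} gives the required bound.
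\end{proof}

\section{Bounded classes of special groups}\label{Sec_Main}

Let $W$ be any right-angled Coxeter group with finite standard generating set $S$. Fix a normal subgroup $\Gamma\lhd W$ of finite index, and put $\Gamma_A:=\Gamma\cap W_A$.

\subsection{Admissible systems}
We will run the same induction for two different targets, so we isolate the properties that it uses.

\begin{defn}\label{Admissible}
An \emph{admissible system} for $\Gamma$ consists of a contractible simplicial set $E_A$ with a $W_A$-action for each $A\subset S$, where $E_\emptyset$ is a point, with the following properties.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} If $B\subset A$, then $E_B\subset E_A$, and the inclusion is $W_B$-equivariant.
\item\label{E2} For $A\perp B$ there are $(W_A\times W_B)$-equivariant simplicial maps $E_A\times E_B\to E_{A\cup B}$, written $(\sigma,\tau)\mapsto\sigma\cdot\tau$. These products are associative, commutative, and compatible with the inclusions, and $E_\emptyset$ is the unit.
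\item\label{E3} Each $\Gamma_A$ is generated by elements that fix a vertex of $E_A$.
\end{enumerate}
\end{defn}

The simplicial sets $EW_A$ satisfy \ref{E1} and \ref{E2}, with the coordinatewise product. We use \ref{E3} only through the following lemma.

\begin{lem}\label{H1}
In an admissible system, $H_1(E_A/\Gamma_A)=0$ for every $A$.
\end{lem}

\begin{proof}
A $\Gamma_A$-invariant $1$-cocycle on $E_A$ is the coboundary of a function $\psi$ on the vertices. For $\gamma\in\Gamma_A$, the function $\gamma\psi-\psi$ is constant. These constants define a homomorphism $\Gamma_A\to\R$, which vanishes by \ref{E3}. So $\psi$ is invariant, and $H^1(E_A/\Gamma_A)=0$.
\end{proof}

\begin{defn}
Let $Y\subset EW_A$ be a simplicial subset. A chain map $f:C_*(Y)\to C_*(E_A)$ is \emph{tame in degree $k$} if the images in $C_k(E_A/\Gamma_A)$ of the $k$-simplices of $Y$ form a bounded subset of a finite-dimensional subspace. It is \emph{tame} if it is tame in every degree. Tame maps of simplicial vector spaces $\R[Y]\to\R[E_A]$ are defined in the same way.
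\end{defn}

By the Dold--Kan correspondence \cite[\S8.4]{Wei94}, passing to normalized chains is an equivalence between simplicial vector spaces and nonnegatively graded chain complexes. So maps $\R[Y]\to\R[E_A]$ correspond bijectively to chain maps $C_*(Y)\to C_*(E_A)$, in a way that respects equivariance and restriction. Tameness is also preserved. Indeed, the correspondence is given by the natural decomposition
\[\R[Y]_k\cong\bigoplus_{[k]\twoheadrightarrow[j]}C_j(Y),\]
whose inclusions and projections are induced by fixed linear combinations of simplicial operators. We use chain maps for extensions. We use simplicial maps for products, because their degreewise tensor product is associative and commutative without any homotopies.

\subsection{The induction}

\begin{lem}\label{Step}
Let $A$ be irreducible, and let $P_A\subset EW_A$ consist of the simplices that lie in a coset of some $W_B$ with $B\subsetneq A$. Every tame $W_A$-equivariant chain map $f:C_*(P_A)\to C_*(E_A)$ that preserves augmentation extends to a tame $W_A$-equivariant chain map on $C_*(EW_A)$.
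\end{lem}

\begin{proof}
If $|A|=1$, then an equivariant extension exists because $W_A$ acts freely on $EW_A$ and $E_A$ is contractible. It is tame because $W_A$ is finite.

Assume that $|A|\ge2$. Let $r$ be given by Proposition \ref{Retraction} for $W_A$, and put $g:=fr$. We use a bar for composition with the projection to $C_*(E_A/\Gamma_A)$. The map $g$ extends $f$, and it is tame in all degrees other than one. In degree one, $\bar g$ takes values in the finite-dimensional space $T:=\bar f(C_1(P_A))$.

By Lemma \ref{H1}, there is a linear map $\eta:T\to C_2(E_A/\Gamma_A)$ such that $\partial\eta$ is the identity on $T\cap\ker\partial$. By averaging over the finite group $W_A/\Gamma_A$, we may take $\eta$ to be equivariant. Since $W_A$ acts freely on edges, there is an equivariant map $h:C_1(EW_A)\to C_2(E_A)$ such that
\[h(e)=0\ \text{ for edges } e\in P_A,\qquad \bar h(e)=\eta\bar g(e)\ \text{ for edges } e\notin P_A.\]
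Put $h=0$ in all other degrees. Then
\[g':=g-\partial h-h\partial\]
is an equivariant chain map extending $f$. It differs from $g$ only in degrees one and two, where $\bar g'$ still has finite rank. It remains to check boundedness in these two degrees.

For an edge $e\notin P_A$, we have $\bar g'(e)=(1-\partial\eta)\bar g(e)$. The map $1-\partial\eta$ vanishes on $T\cap\ker\partial$, so it factors through $\partial|_T$. Thus $\bar g'(e)$ is a fixed linear function of $\partial\bar g(e)=\bar g(\partial e)$, which is bounded.

For a $2$-simplex $\sigma$, let $b_\sigma$ be the part of $\partial\sigma$ that is supported in $P_A$. Then
\[\bar h(\partial\sigma)=\eta\big(\partial\bar g(\sigma)-\bar f(b_\sigma)\big).\]
This is bounded, since $g$ is tame in degree two, $f$ is tame, and $\|b_\sigma\|\le3$.
\end{proof}

\begin{thm}\label{Systems}
If $(E_A)$ is an admissible system for $\Gamma$, then every class in $H^*(\Gamma)$ that comes from $E_S$ is bounded.
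\end{thm}

\begin{proof}
By induction on $|A|$, we construct tame, equivariant, augmentation-preserving simplicial maps $f_A:\R[EW_A]\to\R[E_A]$ with the following two properties.
\begin{enumerate}[label=(\alph*)]
\item The map $f_A$ restricts to $f_B$ for all $B\subset A$.
\item If $A=B\cup B'$ and $B\perp B'$, then $f_A(\sigma\cdot\sigma')=f_B(\sigma)\cdot f_{B'}(\sigma')$ for all simplices $\sigma\in EW_B$ and $\sigma'\in EW_{B'}$ of equal dimension.
\end{enumerate}
Here the products are extended bilinearly. Let $f_\emptyset$ be the identity.

\textit{Case 1.} Suppose that $A$ has components $A_1,\dots,A_l$ with $l\ge2$. Then $EW_A=\prod_i EW_{A_i}$, and we define
\[f_A(\sigma_1\cdots\sigma_l):=f_{A_1}(\sigma_1)\cdots f_{A_l}(\sigma_l).\]
This map is simplicial and equivariant. Property (b) holds because $B$ and $B'$ must be unions of components. For (a), let $B\subsetneq A$. Applying (b) inductively to the decomposition $B=\bigcup_i(B\cap A_i)$, and (a) to each $A_i$, shows that $f_A$ restricts to $f_B$. Since $\prod_i\Gamma_{A_i}\subset\Gamma_A$, the product descends to multilinear maps
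\[\prod_i\R[E_{A_i}/\Gamma_{A_i}]_k\to\R[E_A/\Gamma_A]_k.\]
Hence $f_A$ is tame.

\textit{Case 2.} Suppose that $A$ is irreducible. Each simplex of $P_A$ has the form $x\sigma$ with $x\in W_A$, $\sigma\in EW_B$, and $B\subsetneq A$. Send it to $xf_B(\sigma)$. There is a unique smallest possible $B$, so this is well defined by (a) and equivariance. We obtain an equivariant simplicial map $\R[P_A]\to\R[E_A]$. It is tame, because there are finitely many $B$, and the image of $xf_B(\sigma)$ in $\R[E_A/\Gamma_A]$ depends on $x$ only modulo $\Gamma_A$. Lemma \ref{Step} and the Dold--Kan correspondence give a tame equivariant extension $f_A$. It satisfies (a) by construction, and (b) is trivial for irreducible $A$.

This completes the induction. The chain map of $f_S$ restricts to a $\Gamma$-equivariant augmentation-preserving map $C_*(E\Gamma)\to C_*(E_S)$, so it induces the natural map $H^*(E_S/\Gamma)\to H^*(\Gamma)$. A linear functional is bounded on every bounded subset of a finite-dimensional space. By tameness, every cocycle on $E_S/\Gamma$ therefore pulls back to a bounded cocycle.
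\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Say that a group $G$ has property (B) if every class that comes from $EZ_G$ is bounded. By Lemma \ref{Amenable}, it suffices to prove that virtually compact special groups have (B).

First let $\Gamma\lhd W$ be as above, and put $E_A:=EZ_{W_A}$. Regard the elements of $Z_{W_A}$ as subsets of $W$. Then \ref{E1} is clear. The product of subsets gives \ref{E2}, since a direct product of two amenable groups is amenable. Every $\gamma\in\Gamma_A$ fixes the vertex $\langle\gamma\rangle$, which gives \ref{E3}. The vertex stabilizers of $E_S$ are amenable. By Theorem \ref{Systems} and Lemma \ref{Amenable}(2), the group $\Gamma$ has (B).

A homomorphism $G\to G'$ induces an equivariant map $Z_G\to Z_{G'}$. So it pulls back classes that come from $EZ_{G'}$ to classes that come from $EZ_G$. It also pulls back bounded classes to bounded classes. Hence (B) passes from a group to its retracts. By transfer, a real class is bounded if its restriction to a finite-index subgroup is bounded. Hence (B) also passes from a finite-index subgroup to the whole group. Every finite-index subgroup of $W$ contains a normal one, so Theorem \ref{HW} finishes the proof.
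\end{proof}

\section{Simplicial volume}\label{Sec_App}

\subsection{\texorpdfstring{$L^2$}{L2}-Betti numbers}
Let $\U$ be the algebra of operators affiliated to the von Neumann algebra of a group $G$. It contains $\R G$. We use the following facts from \cite[Chapters 6 and 8]{Luc02}. The last one goes back to Cheeger and Gromov \cite{CG86}.
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} The ring $\U$ is von Neumann regular. So every $\U$-module is flat, and every finitely generated submodule of a projective module is a direct summand.
\item\label{U2} There is a dimension function on $\U$-modules that is additive for short exact sequences and arbitrary direct sums. It is positive on nonzero finitely generated projective modules. The $p$-th $L^2$-Betti number of $G$ is $\dim H_p(G;\U)$.
\item\label{U3} If $H<G$ is amenable and $q\ge1$, then $\operatorname{Tor}^{\R G}_q(\U,\R[G/H])$ has dimension zero.
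\end{enumerate}

The next proposition does not require specialness. By Theorem \ref{MainThm}(2), it implies Theorem \ref{GromovConj}, since $\chi(M)$ is the alternating sum of the $L^2$-Betti numbers.

\begin{prop}\label{L2}
Let $M$ be a closed oriented aspherical $n$-manifold with fundamental group $G$. If $[M]$ maps to zero in $H_n(\Bam G)$, then all $L^2$-Betti numbers of $G$ vanish.
\end{prop}

\begin{proof}
For a simplicial set $E$ with a $G$-action, put
\[\mathcal L_*(E):=H_*(\U\otimes_{\R G}C_*(E)),\qquad \mathcal R_*(E):=H_*(C_*(E)\otimes_{\R G}\U).\]
In the second formula $G$ acts on the right by $c\,g:=g^{-1}c$. These are left and right $\U$-modules respectively.

We claim that $\mathcal L_*(EG)\to\mathcal L_*(EZ_G)$ is injective. Since $EZ_G$ is contractible, this map is the edge homomorphism of the spectral sequence
\[E^1_{pq}=\operatorname{Tor}_q^{\R G}(\U,C_p(EZ_G))\ \Longrightarrow\ H_{p+q}(G;\U).\]
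Each $C_p(EZ_G)$ is a direct sum of modules $\R[G/H]$ with $H$ amenable. By \ref{U2} and \ref{U3}, all terms with $q\ge1$ have dimension zero. So the kernel of the edge homomorphism has dimension zero. On the other hand, $M$ has the homotopy type of a finite complex, so each $H_p(G;\U)$ is finitely generated and projective by \ref{U1}. By \ref{U1} and \ref{U2}, it has no nonzero submodule of dimension zero. This proves the claim, and the same argument applies to $\mathcal R_*$.

The formula $a\otimes b\mapsto a\otimes1\otimes b$ defines a chain map
\[(C_*(E)\otimes C_*(E))_G\to C_*(E)\otimes_{\R G}\U\otimes_{\R G}C_*(E).\]
Precompose it with the Alexander--Whitney diagonal. By flatness and the K\"unneth formula, we obtain a map
\[\theta_E:H_n(E/G)\to\bigoplus_{p+q=n}\mathcal R_p(E)\otimes_\U\mathcal L_q(E)\]
that is natural in $E$. By the claim and flatness, the target for $E=EG$ injects into the target for $E=EZ_G$. So our hypothesis gives $\theta_{EG}[M]=0$.

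Let $\varphi:C_p(EG)\to\U$ be a cocycle that is linear for the right $G$-actions. It induces a $\U$-linear map $\mathcal R_p(EG)\to\U$. By the definition of the cap product,
\[[M]\cap[\varphi]=\pm(\varphi\otimes1)\,\theta_{EG}[M]=0\quad\text{in }H_{n-p}(G;\U).\]
By Poincar\'e duality, every element of $H_{n-p}(G;\U)$ is such a cap product. Hence $H_*(G;\U)=0$.
\end{proof}

\subsection{Davis manifolds}
Let $L$ be a finite flag complex with right-angled Coxeter group $W$. Let $\Gamma=[W,W]$, the kernel of $W\to(\Z/2)^S$. It acts freely on $X$ with quotient $M_L$, which is a compact special cube complex (see \cite{Dav08,HW08}). A set $A$ is a simplex of $\widehat L$ exactly when its components have at most two elements. In that case $W_A$ is a product of groups of order two and infinite dihedral groups, so it is amenable. We show that these subgroups account for all classes of seminorm zero.

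\begin{thm}\label{MomentAngle}
Let $L$ be a finite flag complex. A class $z\in H_*(M_L)$ satisfies $\|z\|_1=0$ if and only if it maps to zero in $H_*(M_{\widehat L})$.
\end{thm}

\begin{proof}
For $A\subset S$, let $E_A$ be the nerve of the poset
\[\{gW_B\mid g\in W_A,\ B\subset A,\ B\in\widehat L\},\]
ordered by inclusion. The corresponding convex subcomplexes $gX_B$ cover $X_A$, because $L\subset\widehat L$. This cover is locally finite and closed under nonempty intersections. By the nerve theorem, $E_A$ is contractible.

Property \ref{E1} is clear. If $B,B'\in\widehat L$ and $B\perp B'$, then $B\cup B'\in\widehat L$, so the product of subsets gives \ref{E2}. The group $\Gamma_A=[W_A,W_A]$ is generated by the conjugates of the commutators $[s,t]$ with $s,t\in A$, and $[s,t]$ fixes the vertex $W_{\{s,t\}}$. So \ref{E3} holds as well. The vertex stabilizers are amenable. By Theorem \ref{Systems} and Lemma \ref{Amenable}(3), $\|z\|_1=0$ if and only if $z$ maps to zero in $H_*(E_S/\Gamma)$.

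A simplex of $E_S/\Gamma$ is given by a chain $B_0\subset\dots\subset B_k$ in $\widehat L$ and a coset of $(\Z/2)^{B_0}$ in $(\Z/2)^S$. So $E_S/\Gamma$ is the barycentric subdivision of $M_{\widehat L}$. The cosets $gW_B$ with $B\in L$ span the barycentric subdivision of $X$ inside $E_S$. Hence the natural map $H_*(\Gamma)\to H_*(E_S/\Gamma)$ is induced by the inclusion $M_L\subset M_{\widehat L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DavisThm}]
Let $K$ be a simplicial complex with vertex set $S$. The group $(\Z/2)^S$ acts on $M_K$ by coordinate reflections. The real cellular chains on which every reflection acts by $-1$ form a direct summand of the chain complex, naturally in $K$. This summand has one basis element in degree $|B|$ for each $B\in K$, including $B=\emptyset$, namely the alternating sum of the faces with free coordinates $B$. It is therefore the augmented simplicial chain complex of $K$, shifted by one degree, and its $n$-th homology is $\widetilde H_{n-1}(K)$.

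When $L$ triangulates $S^{n-1}$, every coordinate reflection reverses the orientation of $M_L$. So $[M_L]$ lies in this summand, where it corresponds to a nonzero multiple of $[L]$. By Theorem \ref{MomentAngle}, $\|M_L\|=0$ if and only if $[L]$ vanishes in $H_{n-1}(\widehat L;\R)$. This is equivalent to its vanishing in $H_{n-1}(\widehat L;\Q)$.
\end{proof}

Counting the cells of $M_L$ gives $\chi(M_L)=2^{|S|}\sum_{B\in L}(-1/2)^{|B|}$, and the sum is the Charney--Davis quantity of $L$. So Theorems \ref{GromovConj} and \ref{DavisThm} give the following.

\begin{cor}
Let $L$ be a flag triangulation of $S^{n-1}$, where $n\ge2$. If $\sum_{B\in L}(-1/2)^{|B|}\ne0$, then $\|M_L\|>0$, and $L$ is not rationally null-homologous in $\widehat L$.
\end{cor}

\end{document}
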